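\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Hh}{\mathbf{H}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\I}{\mathbf{I}_3}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[On unique continuation for anisotropic Maxwell's equations]{On unique continuation from sets of positive measure for time harmonic anisotropic Maxwell's equations}
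\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero set of a time harmonic electromagnetic field when the permittivity $\eps$ and the permeability $\mu$ are real, symmetric and positive definite. For Lipschitz coefficients, a non-trivial field cannot vanish on an open set. We show that it can nevertheless vanish on all but an arbitrarily small part of the volume of a domain, in a $C^\infty$ non-magnetic medium arbitrarily close to a homogeneous crystal. The relevant quantity is the ratio $\kappa$ of the extreme eigenvalues of $\mu^{-1}\eps$. Smooth examples with zero sets of positive measure exist whenever $\kappa$ is large, and there are none when $\kappa$ is close to $1$. Strong unique continuation, which is known for $\kappa=1$, is shown to fail for every $\kappa>1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a connected open set and let $\omega>0$. In units in which the constants of the vacuum equal one, a time harmonic electromagnetic field is a pair $\E,\Hh\in L^2_{\rm loc}(\Omega)^3$ such that
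\begin{equation}\label{eq:maxwell}
\nabla\wedge\E-i\omega\mu(x)\Hh=0,\qquad \nabla\wedge\Hh+i\omega\eps(x)\E=0\quad\text{in }\Omega .
\end{equation}
We take $\eps$ and $\mu$ to be real symmetric matrices, uniformly positive definite and at least Lipschitz continuous. There are three classical forms of unique continuation.
\begin{itemize}
\item[(W)] A solution which vanishes on a non-empty open set is zero.
\item[(M)] A solution which vanishes on a set of positive measure is zero.
\item[(S)] A solution which vanishes to infinite order at a point $x_0$ is zero. Here the hypothesis means that $\int_{B(x_0,r)}|\E|^2+|\Hh|^2=O(r^k)$ for every $k$.
\end{itemize}
Each implies the one before it. Property (W) is known, and Ball, Capdeboscq and Tsering Xiao \cite{BCT} deduced from it that the scattering problem has at most one solution in piecewise Lipschitz media, even in the presence of defects of small measure. Property (M) is what guarantees that a field reaches every defect of positive volume.

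This paper is about (M) and (S). Both hold for a scalar elliptic equation with real Lipschitz coefficients. The system \eqref{eq:maxwell}, however, carries two metrics, and we measure their discrepancy by
\[
\kappa(\eps,\mu):=\frac{\lambda_{\max}(\mu^{-1}\eps)}{\lambda_{\min}(\mu^{-1}\eps)}\geq1 .
\]
Thus $\kappa=1$ exactly when $\eps$ and $\mu$ are proportional. We call the pair \emph{biaxial} if $\mu^{-1}\eps$ has three distinct eigenvalues. We shall find absolute constants $1<\kappa_0\le\kappa_1$ for which the situation in smooth media is as follows.
\[
\begin{array}{c|ccc}
 & \text{(W)} & \text{(M)} & \text{(S)}\\ \hline
\kappa=1 & \text{holds} & \text{holds} & \text{holds}\\
1<\kappa<\kappa_0 & \text{holds} & \text{holds (Theorem \ref{thm:weak})} & \text{can fail (Theorem \ref{thm:point})}\\
\kappa\geq\kappa_1 & \text{holds} & \text{can fail (Theorem \ref{thm:main})} & \text{can fail}
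\end{array}
\]
The first row and the first column were known.

We use two elementary reductions. A linear change of variables $x\mapsto Sx$ with $\det S>0$ preserves \eqref{eq:maxwell}, replacing $\eps$ by $S\eps S^T/\det S$ and likewise for $\mu$. Multiplying $\eps$ or $\mu$ by a positive constant amounts to changing $\omega$ and the normalisation of the fields. Hence only the ratios of the eigenvalues of $\mu^{-1}\eps$ matter for a constant pair. Secondly, writing $\Hh$ for $i\Hh$ gives the real system
\begin{equation}\label{eq:real}
\nabla\wedge\E=\omega\mu\Hh,\qquad\nabla\wedge\Hh=\omega\eps\E .
\end{equation}
The dot product on $\mathbb C^3$ is bilinear, $\zeta^\perp$ refers to this product, and $|X|$ is the operator norm of a matrix $X$.

\section{Main result}

\begin{thm}\label{thm:main}
There is an absolute constant $\kappa_1$ with the following property. Let $(\eps_*,\mu_*)$ be a constant pair with $\kappa(\eps_*,\mu_*)\ge\kappa_1$. Let $\Omega$ be bounded, and let $\omega>0$, $\eta>0$ and $k\in\mathbb N$. Then there exist real symmetric positive definite $\eps,\mu\in C^\infty(\bar\Omega)^{3\times3}$ with
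\[
\|\eps-\eps_*\|_{C^k}+\|\mu-\mu_*\|_{C^k}<\eta,
\]
a solution $\E,\Hh\in C^\infty(\bar\Omega)^3$ of \eqref{eq:maxwell} which vanishes on no non-empty open set, and a compact set $K\subset\bar\Omega$, such that
\[
|\Omega\setminus K|<\eta\qquad\text{and}\qquad \partial^\alpha\E=\partial^\alpha\Hh=0\ \text{ on }K\text{ for every }\alpha .
\]
If $(\eps_*,\mu_*)$ is biaxial, one can take $\mu\equiv\mu_*$.
\end{thm}

For example, one can have $\mu\equiv\I$ and $\eps$ arbitrarily close to $\diag(1,\Lambda,\Lambda^2)$, for any sufficiently large $\Lambda$.

Property (W) was proved by Leis \cite{Leis} for $C^2$ coefficients, by Eller and Yamamoto \cite{EY} for $C^1$ coefficients, and by Nguyen and Wang \cite{NW} for Lipschitz coefficients. Demchenko \cite{Dem} showed that it fails for H\"older continuous ones. Vogelsang \cite{Vog} and \=Okaji \cite{Oka} proved (S) for $C^1$ coefficients when $\eps(x_0)$ and $\mu(x_0)$ are proportional. Without this restriction, \cite{NW} excludes only vanishing faster than $\exp(-r^{-s})$, for a certain $s>0$; see also \cite{CK} for products of operators with Gevrey coefficients. Alinhac's counterexamples \cite{Ali} suggest that the restriction is needed. They concern a single point, however, and rely on the free choice of a lower order term, which \eqref{eq:maxwell} does not offer. We know of no earlier counterexample to (S) or (M) for \eqref{eq:maxwell} with Lipschitz coefficients. We use the result of \cite{NW} in the following form.

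\begin{thm}[\cite{NW}]\label{thm:NW}
Property {\rm(W)} holds for locally Lipschitz $\eps$ and $\mu$.
\end{thm}

The proof of Theorem~\ref{thm:main} has two steps. In Proposition~\ref{prop:field} we show that if a weight $\ph$ is a strict subsolution of a certain nonlinear equation, then a slightly perturbed medium carries a non-trivial field bounded by $e^\ph$. In Proposition~\ref{prop:weight} we construct such a weight which tends to $-\infty$ at a set of nearly full measure.

Three ingredients are classical. Cutting off one solution where another dominates it, and absorbing the error in the coefficients, goes back to Pli\'s \cite{Plis}; see also \cite{Fil,Dem}. Our wave packets are a version of those of H\"ormander \cite[Chapter VI]{Hor}. Rank-one oscillations of a Hessian are a standard tool of convex integration \cite{MS}.

\subsection{From weights to fields}

Fix $\omega>0$ and a constant pair with $\kappa(\eps_*,\mu_*)>1$. For $A\in\{\eps_*,\mu_*\}$, a plane $P\subset\R^3$ through the origin and a real symmetric matrix $X$, put
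\[
\tr_{A,P}X:=Xu\cdot u+Xv\cdot v,
\]
where $(u,v)$ is any basis of $P$ which is orthonormal for the metric $A^{-1}$. For $p\in\R^3\setminus\{0\}$ define
\[
\F(p,X):=\max\big\{\tr_{A,P}X:\ A\in\{\eps_*,\mu_*\},\ Ap\in P\big\}.
\]
We need a quantitative meaning for the inequality $\F(\nabla\ph,\nabla^2\ph)>0$ when $\ph$ is only Lipschitz.

\begin{defn}
A \emph{$\Theta$-minorant} of $\ph$ at $x$ is a polynomial
\[
q(y)=\ph(x)+p\cdot(y-x)+\tfrac12X(y-x)\cdot(y-x)
\]
such that $q\le\ph$ in the part of $B(x,1/\Theta)$ where $\ph$ is defined, $|X|\le\Theta$, and
\[
\F(p',X)\ge1/\Theta\quad\text{for all }p'\ne0\text{ with }|p'-p|\le1/\Theta .
\]
It is \emph{regular} if in addition $|p|\ge1/\Theta$.
\end{defn}

Let $K_0\supset K_1\supset\cdots$ be compact sets with intersection $K$, and put $S_j=K_j\setminus K_{j+1}$. Let $\ph$ be a real function on $\R^3\setminus K$.

\begin{assume}\label{ass}
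There are numbers $0<r_j\le1\le N_j$ and $\Theta_j\ge2$, and a constant $C$, such that:
\begin{itemize}
\item[(a)] $\sum_j N_j^{-1}<\infty$, $\ \log\Theta_j/\log N_j\to0$, $\ r_j\ge N_j^{-C}$ and $N_j\le N_{j+1}\le\Theta_jN_j$.
\item[(b)] If $x\in S_j$, the ball $B(x,r_j/\Theta_j)$ meets neither $K$ nor any $S_i$ with $|i-j|\ge2$. The function $y\mapsto\ph(x+r_jy)/N_j$ is $\Theta_j$-Lipschitz in $B(0,1/\Theta_j)$ and has a regular $\Theta_j$-minorant at $0$.
\item[(c)] $\ph\le-N_j/\Theta_j$ on $S_j$.
\end{itemize}
\end{assume}

\begin{prop}\label{prop:field}
Let Assumption~\ref{ass} hold, and let $\eta>0$, $k\in\mathbb N$. In the interior of $K_0$ there exist smooth real symmetric $\eps,\mu$, within $\eta$ of $\eps_*,\mu_*$ in $C^k$, and a smooth real solution of \eqref{eq:real}, with the following properties.
\begin{itemize}
\item[(i)] $\E$, $\Hh$, $\eps-\eps_*$ and $\mu-\mu_*$ vanish with all their derivatives on $K$, and $|\E|+|\Hh|\le e^\ph$ outside $K$.
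\item[(ii)] The zeros of $(\E,\Hh)$ in $S_0$ are covered by finitely many balls whose radii have sum less than $\eta$.
\end{itemize}
In the biaxial case one can take $\mu\equiv\mu_*$, and {\rm(ii)} holds for the zeros of $\E$.
\end{prop}

We first construct the building blocks. Write $\Lo_w\U=\nabla\wedge(\mu_*^{-1}\nabla\wedge\U)-w^2\eps_*\U$.

\begin{lem}\label{lem:packet}
There is $C_0=C_0(\eps_*,\mu_*,\omega)$ with the following property. Let $\Theta\ge2$, $N\ge\Theta^{C_0}$ and $0<w\le\omega$. Suppose that $\Theta^{-1}\le|p|\le\Theta$, $|X|\le\Theta$ and $\F(p,X)\ge\Theta^{-1}$. Then there are complex solutions $\U_1,\U_2,\U_3$ of $\Lo_w\U=0$ in $\R^3$ such that, for $|y|\le N^{-2/5}$,
\begin{equation}\label{eq:packet}
|\partial^\alpha\U_a(y)|\le C_\alpha N^{2|\alpha|+1}\exp\Big(N\big(p\cdot y+\tfrac12Xy\cdot y-N^{-1/100}|y|^2\big)\Big).
\end{equation}
For $|y|\le N^{-2}$, at least one of $|\det(\U_a)_{a}|$ and $|\det(\nabla\wedge\U_a)_a|$ is at least $1/N$. In the biaxial case the first one is.
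\end{lem}

\begin{proof}
The constants $C$ below do not depend on $C_0$, which is chosen last.

\emph{Choice of directions.} Let $A$ attain the maximum in $\F(p,X)$, and let $A'$ be the other matrix of the pair. The vectors $\zeta=p+i\xi$, $\xi\in\R^3$, with $A\zeta\cdot\zeta=0$ form an ellipse, which we parametrise by an angle. For such $\zeta$,
\[
V:=A\zeta=(Ap\cdot p)^{1/2}(u+iv),
\]
where $(u,v)$ is orthonormal for $A^{-1}$. Every plane containing $Ap$ is spanned by such a pair. Hence $XV\cdot\bar V\ge\Theta^{-C}|V|^2$ on an arc of angle $\Theta^{-C}$.

Put $e^0(\zeta)=\zeta$ if $A=\eps_*$, and $e^0(\zeta)=\eps_*\zeta\wedge\mu_*\zeta$ if $A=\mu_*$. In the second case $\zeta\wedge e^0=-(\eps_*\zeta\cdot\zeta)\mu_*\zeta$. In both cases $e^0\in(\eps_*\zeta)^\perp$ and $\zeta\wedge\mu_*^{-1}(\zeta\wedge e^0)=0$.

The ellipse gives infinitely many points of the irreducible projective conic $A\zeta\cdot\zeta=0$. So no non-zero linear form vanishes on it, and the only quadratic forms which do are the multiples of $A$. Therefore $A'\zeta\cdot\zeta\not\equiv0$, and the vectors $\zeta$ span $\mathbb C^3$. In the biaxial case the vectors $\eps_*\zeta\wedge\mu_*\zeta$ also span $\mathbb C^3$: in coordinates diagonalising both matrices, their components are non-zero multiples of $\zeta_2\zeta_3$, $\zeta_3\zeta_1$ and $\zeta_1\zeta_2$.

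For three points $\zeta^1,\zeta^2,\zeta^3$ of the ellipse, form the product of the numbers $A'\zeta^a\cdot\zeta^a$, of $\det(\zeta^a)_a$ and, in the biaxial case, of $\det(e^0(\zeta^a))_a$. It is a non-zero trigonometric polynomial of bounded degree in three angles. Its maximum modulus is bounded below for $|p|=1$, by compactness. By Lagrange interpolation, its maximum modulus on a box of side $\delta$ is at least $c\delta^C$. Using homogeneity, we can thus choose $\zeta^1,\zeta^2,\zeta^3$ on our arc so that every factor has modulus at least $\Theta^{-C}$. Let $\zeta$ be one of these three vectors.

\emph{Plane waves.} Put $\nu=w^2/N^2$. The field $e\exp(N\zeta'\cdot y)$ is a solution if
\[
L(\zeta',\nu)e:=\zeta'\wedge\mu_*^{-1}(\zeta'\wedge e)-\nu\eps_*e=0 .
\]
Now $L(\zeta',\nu)$ maps $(\eps_*\zeta')^\perp$ into $\zeta'^\perp$. Choose holomorphic bases of these planes near $\zeta$, with vector products $\eps_*\zeta'$ and $\zeta'$. Apply twice the identity $(\zeta'\wedge f)\wedge(\zeta'\wedge g)=(\zeta'\cdot(f\wedge g))\zeta'$. It shows that at $\nu=0$ the resulting $2\times2$ matrix has determinant
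\[
(\eps_*\zeta'\cdot\zeta')(\mu_*\zeta'\cdot\zeta')/\det\mu_* .
\]
The gradient of this function at $\zeta$ is a multiple of $V$ of size at least $\Theta^{-C}$. In particular the matrix at $(\zeta,0)$ has rank one and an entry of size at least $\Theta^{-C}$. The implicit function theorem now gives solutions of $L(\zeta(\theta),\nu)e(\theta)=0$, holomorphic in $\theta\in V^\perp$, $|\theta|\le\Theta^{-C}$, with
\[
|\zeta(\theta)-\zeta-\theta|\le\Theta^C(|\theta|^2+\nu),\qquad|e(\theta)-e^0(\zeta)|\le\Theta^C(|\theta|+\nu).
\]

\emph{Superposition.} Let $\sigma=XV\cdot\bar V/|V|^2\ge\Theta^{-C}$ and $X'=X-\sigma\I$, so that $X'u\cdot u+X'v\cdot v=0$. This is the compatibility condition for a real symmetric $Y$ with $Yu=-X'v$ and $Yv=X'u$. Then $M=X'+iY$ satisfies $MV=0$, and we can take $|M|\le\Theta^C$. By Takagi's factorisation, $M=ZZ^T$ with $|Z|^2=|M|$ and with the range of $Z$ equal to that of $M$, which lies in $V^\perp$. Define the exact solution
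\[
\U(y)=(2\pi)^{-3/2}\int_{[-N^{1/8},N^{1/8}]^3}e(\theta)\,e^{N\zeta(\theta)\cdot y-g\cdot g/2}\,dg,\qquad\theta=N^{-1/2}Zg .
\]
Let $y\in\mathbb C^3$, $|y|\le2N^{-2/5}$. Put $\Phi(y)=\zeta\cdot y+\frac12My\cdot y$ and $g_0=N^{1/2}Z^Ty$, so that $|g_0|\le\Theta^CN^{1/10}$. For complex $|g|\le3N^{1/8}$ the integrand is holomorphic and equals
\[
e^{N\Phi(y)}\,e^{-(g-g_0)\cdot(g-g_0)/2}\big(e^0(\zeta)+O(\Theta^CN^{-3/20})\big).
\]
Shift the three segments of integration by the components of $i\,\Im g_0$. On the connecting segments the Gaussian is $O(\exp(-N^{1/4}/8))$. We obtain
\[
\U=e^{N\Phi}\big(e^0(\zeta)+O(N^{-1/8})\big),\qquad\nabla\wedge\U=Ne^{N\Phi}\big(\zeta\wedge e^0(\zeta)+O(N^{-1/8})\big),
\]
the second formula being proved in the same way. For real $y$ we have $\Re\Phi=p\cdot y+\frac12X'y\cdot y$, so Cauchy's estimates on balls of radius $N^{-2}$ give \eqref{eq:packet}. For $|y|\le N^{-2}$ we have $|N\Phi|\le1$, and the bounds on the determinants follow from the choice of the $\zeta^a$.
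\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Multiply $\ph$ and all the $N_j$ by a large number $T$, keeping their names. Assumption~\ref{ass} is preserved. As $T\to\infty$ we have $\Theta_j=N_j^{o(1)}$ and $N_{j\pm1}=N_j^{1+o(1)}$ uniformly in $j$, and $\sum N_j^{-1}\to0$. Constants below are independent of $j$ and $T$.

Put $\ell_j=r_jN_j^{-2}$. By (b), $\ph$ varies by at most $1$ on any ball of radius $2\ell_j$ centred in $S_j$. Call a field $f$ \emph{moderate} if, for all $\alpha$ and $j$,
\[
|\partial^\alpha f|\le C_\alpha N_j^{C_\alpha}e^\ph\quad\text{within distance }2\ell_j\text{ of }S_j .
\]
Call it \emph{negligible} if this holds with an extra factor $\exp(-N_j^c)$, for some $c>0$.

\emph{An approximate solution.} Choose a maximal $\ell_j$-separated subset of each $S_j$; it has at most $N_j^C$ points. At each of its points $z$, apply Lemma~\ref{lem:packet} to the minorant in (b), with $N=N_j$ and $w=\omega r_j$. Let $\chi\in C_c^\infty(B(0,1))$ equal $1$ on $B(0,1/2)$, and set
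\[
\E(x)=\Re\sum_{j,z,a}c_{z,a}\,e^{\ph(z)}\chi\Big(N_j^{2/5}\frac{x-z}{r_j}\Big)\U_{z,a}\Big(\frac{x-z}{r_j}\Big),\qquad\Hh=\omega^{-1}\mu_*^{-1}\nabla\wedge\E ,
\]
where $|c_{z,a}|\le1$. By (b), only the generations $j-1,j,j+1$ contribute near $S_j$. By \eqref{eq:packet} and the definition of a minorant, $\E$ and $\Hh$ are moderate. Each term solves the equation except where its cut-off varies, and there \eqref{eq:packet} gains the factor $\exp(-N_j^{19/100}/4)$. So $\Lo_\omega\E$ is negligible.

\emph{Choice of the coefficients.} Put $\G=\E$ in the biaxial case and $\G=(\E,\Hh)$ otherwise. Let the $c_{z,a}$ be independent and uniformly distributed in the unit disc. Given $x\in S_j$, take a net point $z\in S_j$ with $|x-z|\le\ell_j$, and condition on all coefficients except the three attached to $z$. The determinant bound in Lemma~\ref{lem:packet} gives
\[
\mathbb P\big(|\G(x)|\le\delta e^{\ph(x)}\big)\le N_j^C\delta^3\qquad(\delta>0).
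\]
Let $\delta_j=N_j^{-L}\le\ell_j$, with $L$ to be fixed. Cover $S_j$ by at most $C\delta_j^{-3}$ closed balls of radius $\delta_j$ centred in $S_j$. Call such a ball \emph{bad} if $|\G|\le\delta_je^\ph$ at one of its points. Since $\G$ is moderate, $|\G|\le N_j^C\delta_je^\ph$ at the centre of a bad ball. The expected number of bad balls of generation $j$ is therefore at most $N_j^{C_1}$, with $C_1$ independent of $L$. As $\sum N_j^{-1}<1$, Markov's inequality lets us fix the coefficients so that this number is at most $N_j^{C_1+1}$ for every $j$.

\emph{Removal of the error near the zeros.} Fix $L$ so large that the diameters of the doubled bad balls of generations $j-1,j,j+1$ have sum less than $\ell_j$, for all $j$. Let $\mathcal C$ be a connected component of the union of all the open doubled bad balls, and let $z\in S_j$ be the centre of one of its balls. By (b), no other generation reaches $B(z,2\ell_j)$. Hence $\mathcal C\subset B(z,\ell_j)$.

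The symbol of $\Lo_\omega$ has a determinant which is not identically zero. So $\Lo_\omega$ has a real fundamental solution $\Gamma$, which is locally a distribution of finite order. Take $\chi_1\in C_c^\infty(B(z,2\ell_j))$ equal to $1$ on $B(z,\ell_j)$, and $\chi_2\in C_c^\infty(\mathcal C)$ equal to $1$ near the bad balls in $\mathcal C$. Their derivatives can be bounded by powers of $N_j$. Subtract $\chi_2\,\Gamma*(\chi_1\Lo_\omega\E)$ from $\E$. Do this for every component, and redefine $\Hh$ and $\G$ accordingly. The change is negligible. The error
\[
\Rr:=\omega^{-1}\nabla\wedge\Hh-\eps_*\E=\omega^{-2}\Lo_\omega\E
\]
is still negligible, and now vanishes near every bad ball. On $S_j$, outside the bad balls, $|\G|\ge\frac12\delta_je^\ph$.

\emph{Absorption of the error.} For real vectors $f$ and $e\ne0$, the symmetric matrix
\begin{equation}\label{eq:absorb}
\mathsf S(f,e)=\frac{f\otimes e+e\otimes f}{|e|^2}-\frac{(f\cdot e)\,e\otimes e}{|e|^4}
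\end{equation}
satisfies $\mathsf S(f,e)e=f$. We set it equal to zero wherever $f=0$. In the biaxial case take $\eps=\eps_*+\mathsf S(\Rr,\E)$ and $\mu=\mu_*$.

Otherwise, let $\vartheta$ be a smooth function of $|\E|^2/|\G|^2$, equal to $1$ when this ratio is below $1/3$ and to $0$ when it is above $2/3$. Replace $\E$ by $\E'=\E+\vartheta\eps_*^{-1}\Rr$, keep $\Hh$, and take
\[
\eps=\eps_*+\mathsf S\big((1-\vartheta)\Rr,\E'\big),\qquad\mu=\mu_*+\mathsf S\big(\omega^{-1}\nabla\wedge(\vartheta\eps_*^{-1}\Rr),\Hh\big).
\]

In either case \eqref{eq:real} holds exactly in $K_0\setminus K$. In each use of $\mathsf S$, the first argument is negligible, and on its support in $S_j$ the second has modulus at least $\delta_je^\ph/8$. Therefore
\[
|\partial^\alpha(\eps-\eps_*)|+|\partial^\alpha(\mu-\mu_*)|\le C_\alpha N_j^{C_\alpha}\exp(-N_j^c)\quad\text{on }S_j .
\]
As $x$ approaches $K$, its index $j$ tends to infinity. So all these derivatives tend to zero, and by (c) so do those of the fields. Extension by zero to $K$ gives smooth functions. For large $T$ we obtain the $C^k$ bound, and (i) for the original weight. The bad balls of generation $0$ give (ii).
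\end{proof}

\subsection{A weight which is singular on a set of positive measure}

Put $\Lambda=\kappa(\eps_*,\mu_*)^{1/2}$. By the reductions in the introduction we may assume that
\begin{equation}\label{eq:normal}
\eps_*=\diag(\Lambda,1,t_1),\qquad\mu_*=\diag(1,\Lambda,t_2),\qquad\Lambda^{-1}\le t_1,t_2\le1 .
\end{equation}
Let $Q_0=(-\frac12,\frac12)^3$. All cubes have sides parallel to the axes, and $tQ$ is the concentric dilate of $Q$.

\begin{prop}\label{prop:weight}
If $\Lambda$ exceeds an absolute constant, then for every $\eta>0$ there exist $\ph$ and $(K_j)$ satisfying Assumption~\ref{ass}, with $K_0=\bar Q_0$, $K_1\subset Q_0$ and $|K|>1-\eta$.
\end{prop}

The construction alternates two operations. The first uses both metrics. It doubles a positive Hessian on a slightly smaller cube, and spoils it in the remaining shell. The second uses the fact that $\tr_{A,P}$ ignores the direction normal to $P$. It restores a positive Hessian on almost all of the spoiled region, but only on much smaller cubes. For large $\Lambda$, the gain in the first outweighs on average the loss of scale in the second.

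We assume from now on that $\Lambda$ exceeds a large absolute constant. It is important that \emph{all constants up to and including Lemma~\ref{lem:restore} are absolute}.

The function $\F$ is homogeneous of degree zero in $p$, and is non-decreasing and positively homogeneous in $X$. Moreover,
\begin{gather}
\F(p,X)\ge\Lambda\max(X_{11},X_{22})-|X|,\label{eq:F1}\\
\F(p,n\otimes n)\ge\Lambda^{-1}\quad\text{if }|n|=1,\label{eq:F2}\\
|\F(p,X)-\F(p',X')|\le2\Lambda|X-X'|+C\Lambda^2|X|\,|p-p'|/|p| .\label{eq:F3}
\end{gather}
For \eqref{eq:F1}, use a plane containing $\eps_*p$ and $e_1$, or one containing $\mu_*p$ and $e_2$. For \eqref{eq:F2}, use a plane containing $Ap$ and $An$. For \eqref{eq:F3}, conjugate by $A^{1/2}$ and rotate the plane.

Say that $\ph$ is \emph{$\Theta$-admissible} in an open cube if it differs there from a linear function by a $\Theta$-Lipschitz function, and its restriction to the cube has a $\Theta$-minorant at every point. We use two simple rules.

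\emph{Scaling.} For a cube $Q\subset Q_0$ with centre $z$ and side $r$, and for $b\ge1$, put
\[
\ph_{Q,b}(y)=\ph(z+ry)/(br^2),\qquad y\in Q_0 .
\]
If $\ph$ is $\Theta$-admissible in $Q_0$, then $\ph_{Q,1}$ is $\Theta/r$-admissible. If $\ph_{Q,b}$ is $\Theta$-admissible, then $\ph$ is $b\Theta/r$-admissible in $Q$.

\emph{Gluing.} Let a $\Theta$-admissible function be altered in finitely many disjoint subcubes, only at distance at least $1/\Theta'$ from their boundaries, so as to be $\Theta'$-admissible in each. Then the result is $(\Theta+2\Theta')$-admissible. Indeed, a ball of radius $1/(\Theta+2\Theta')$ either lies in one subcube or misses all the alterations, and the old and new gradients agree near the boundary of each subcube.

\begin{lem}\label{lem:double}
Let $m=\lfloor\sqrt{\Lambda/3}\rfloor$ and let $\ph$ be a quadratic with Hessian $\I$. There is a $\Lambda$-admissible function in $Q_0$ which equals $\ph$ within distance $1/m$ of $\partial Q_0$, and is a quadratic with Hessian $2\I$ in $(1-4/m)Q_0$.
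\end{lem}

\begin{proof}
Add to $\ph$ the maximum of the seven functions
\[
\tfrac12|x|^2-1,\qquad-m^2\big(\tfrac12-\tfrac1m\pm x_i\big)_+^2\quad(i=1,2,3).
\]
This maximum is zero within distance $1/m$ of $\partial Q_0$, equals the first function in $(1-4/m)Q_0$, and is $2m$-Lipschitz. At each point, the sum is touched from below by a quadratic with Hessian $2\I$ or $\I-2m^2e_i\otimes e_i$. For each of these matrices \eqref{eq:F1} gives $\F\ge\Lambda-2m^2\ge1$, whatever the gradient.
\end{proof}

The next lemma reduces an admissible function to quadratics without critical points.

\begin{lem}\label{lem:lift}
Let $\ph$ be $\Theta$-admissible in $Q_0$, with $\Theta\ge\Lambda$. Let $S\subset Q_0$ be at distance at least $2/\Theta$ from $\partial Q_0$. There is a $\Theta^C$-admissible $\ph'\ge\ph$, with $\ph'>\ph$ on $S$ and $\ph'=\ph$ outside the $1/\Theta$-neighbourhood of $S$. There is also a list of at most $\Theta^C$ quadratics such that, at each point where $\ph'>\ph$, one of them is a regular $\Theta^C$-minorant of $\ph'$.
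\end{lem}

\begin{proof}
Put $\rho=\Theta^{-3}$ and $h=\Theta^{-11}$. For each $z$ in a maximal $h$-separated subset of $S$, let $P_z$ be a $\Theta$-minorant at $z$, and set
\[
q_z(x)=P_z(x)-\tfrac12\rho|x-z|^2+\tfrac14\rho^3\qquad\text{in }B(z,2\rho).
\]
Then $q_z\ge\ph+\rho^3/8$ for $|x-z|\le h$, and $q_z\le\ph-\rho^3/4$ for $\rho\le|x-z|<2\rho$. Also $|\nabla q_z-\nabla P_z(z)|\le4\Theta^{-2}$. By \eqref{eq:F3},
\[
\F(p',\nabla^2q_z)\ge1/(2\Theta)\quad\text{if }p'\ne0\text{ and }|p'-\nabla P_z(z)|\le1/\Theta .
\]
In particular $\nabla^2q_z$ has a unit eigenvector $v$ with eigenvalue $\lambda\ge1/(4\Theta^2)$.

If $|\nabla P_z(z)|\ge1$, put $q_z$ on the list; then $|\nabla q_z|\ge1/2$. Otherwise put on the list the two quadratics $q_z\pm h\,\partial_vq_z$. They have the same Hessian as $q_z$, and differ from it by at most $2h$ in value and $2\Theta h$ in gradient. At any point, the larger of the two has a derivative in the direction $v$ of modulus $|\partial_vq_z|+h\lambda\ge h\lambda$.

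Let $\ph'$ be the maximum of $\ph$ and of the listed quadratics, each taken in its own ball. A listed quadratic can attain the maximum at $x$ only if $|x-z|<\rho$. It then lies below $\ph'$ in $B(x,\rho)$, and is a regular $\Theta^C$-minorant. Where $\ph'=\ph$ the old minorant remains valid. The Lipschitz bound follows from the bounds on the gradients.
\end{proof}

\begin{lem}\label{lem:restore}
There is an absolute integer $C_*\ge1$ with the following property. Let $\ph$ be $\Theta$-admissible in $Q_0$, where $\Theta\ge\Lambda$ is an integer. Then there is a $\Theta^{C_*}$-admissible function, equal to $\ph$ within distance $\Theta^{-C_*}$ of $\partial Q_0$, which is a quadratic with Hessian $\I$ on each of a proportion at least $1-1/\Theta$ of the cubes of the grid of side $\Theta^{-C_*}$ in $Q_0$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:lift} with $\Theta^2$ in place of $\Theta$ and $S=(1-4\Theta^{-2})Q_0$. Let $\Xi=\Theta^C\ge\Theta^2$ be an integer bound for the quantities in its conclusion.

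Take a grid of side $\rho$. The zero set of a non-zero polynomial of degree at most two meets at most $C\rho^{-2}$ of its cubes; see \cite{Won}. Discard the cubes which are not contained in $S$, and those on which two distinct listed quadratics agree somewhere. If $\rho\le\Xi^{-3}$, their volume is $O(\Theta^{-2})$. On each remaining cube the function is a single listed quadratic. After scaling with $b=1$, it becomes, up to a constant,
\[
p\cdot y+\tfrac12Xy\cdot y,\qquad|X|\le\Xi,\quad\F(p,X)\ge\Xi^{-1},\quad|p|\ge(\Xi\rho)^{-1}.
\]

We claim that there is $\psi\in C_c^\infty(Q_0)$, vanishing within distance $\delta:=\Xi^{-3}$ of $\partial Q_0$, such that
\begin{equation}\label{eq:frozen}
\|\psi\|_{C^3}\le\Xi^{C_2},\qquad\F(p,X+\nabla^2\psi)\ge1/(2\Xi)\quad\text{in }Q_0,
\end{equation}
and such that $X+\nabla^2\psi=\I$ on disjoint cubes of side at least $\Xi^{-C_2}$ and total volume $1-O(\delta)$. Here the first argument of $\F$ is frozen, and $C_2$ does not depend on $\rho$.

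Let $0\le\chi\le1$ vanish within distance $\delta$ of $\partial Q_0$ and equal $1$ in $(1-4\delta)Q_0$, with $|\partial^\alpha\chi|\le C_\alpha\delta^{-|\alpha|}$. Let $g$ be $1$-periodic with mean zero, where $1-g''$ is a periodised non-negative bump of mass one and width $\delta$. Then $g$ and $g'$ are bounded. For a unit vector $n$ put
\[
\psi_n(y)=th^2\chi(y)\,g(n\cdot y/h),\qquad t=\Xi^{11},\quad h=\Xi^{-18}.
\]
Then
\[
\nabla^2\psi_n=\lambda(y)\,t\,n\otimes n+O(\Xi^{-4}),\qquad\lambda\le1 .
\]
Moreover $\nabla^2\psi_n=t\,n\otimes n$ on grid cubes of side $\delta h$ and total volume $1-O(\delta)$.

Choose $A$ and $P$ attaining $\F(p,X)$, and let $n$ be the Euclidean unit normal of $P$. We build $\psi$ in three stages. The second and third are carried out on each good cube of the preceding stage, scaled to $Q_0$ with $b=1$.
\begin{enumerate}
\item Add $\psi_n$. As $\tr_{A,P}(n\otimes n)=0$, we keep $\F\ge\Xi^{-1}-C\Xi^{-3}$. On the good cubes the Hessian is $X+t\,n\otimes n$.
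\item Add $\frac12\chi(y)(\I-X)y\cdot y$, whose Hessian is $O(\Xi^7)$. By \eqref{eq:F2} and \eqref{eq:F3}, $\F\ge\Xi^{10}-C\Xi^8$. On the good cube $(1-4\delta)Q_0$ the Hessian is $\I+t\,n\otimes n$.
\item Subtract $\psi_n$. As $\lambda\le1$, the Hessian stays above $\frac12\I$, so $\F\ge1/\Lambda$. On the good cubes the Hessian is $\I$.
\end{enumerate}
This proves the claim.

The gradient of $p\cdot y+\frac12Xy\cdot y+\psi$ is $p+O(\Xi^{C_2})$. Now take $\rho$ to be a sufficiently large fixed power of $1/\Xi$. By \eqref{eq:F3} and \eqref{eq:frozen}, $\F\ge1/(4\Xi)$ at the true gradient and Hessian. The Taylor polynomial of order two at any $y_0$, less $\Xi^{-4}|y-y_0|^2$, is then a $\Xi^C$-minorant. Scale back and glue. The good cubes have side at least $\Theta^{-C}$ and total volume $1-O(\Theta^{-2})$, and the lemma follows for $C_*$ large enough.
\end{proof}

We can now combine the two operations. From here on, constants may depend on $\Lambda$.

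\begin{lem}\label{lem:step}
If $\Lambda$ exceeds an absolute constant, there are $c,C>0$ such that the following holds for every large integer $l$. Let $\ph$ be a quadratic with Hessian $\I$ and $|\nabla\ph|\ge1$ in $Q_0$. There is a $2^{Cl}$-admissible $\ph'$, with a regular $2^{Cl}$-minorant at every point, which equals $\ph$ within distance $2^{-Cl}$ of $\partial Q_0$. There is also a family of grid cubes $Q$ of side $2^{-9l}$ and total volume at least $1-2^{-cl}$, such that $2Q\subset Q_0$ and
\[
\nabla^2\ph'=2^{20l}\I,\qquad|\nabla\ph'|\ge2^{11l}\quad\text{in }2Q .
\]
\end{lem}

\begin{proof}
Let $\Xi_1=\lceil\Lambda\rceil^2$ and $\Xi_{k+1}=\Xi_k^{2C_*}$. We alter $\ph$ along a tree of cubes, each with a label $(b,k)$. The label $(b,0)$ means that $\ph_{Q,b}$ is a quadratic with Hessian $\I$. For $k\ge1$, the label $(b,k)$ means that $\ph_{Q,b}$ is $\Xi_k$-admissible. The root is $Q_0$, with label $(1,0)$.
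\begin{itemize}
\item If $k=0$, apply Lemma~\ref{lem:double} to $\ph_{Q,b}$. One child is $(1-4/m)Q$, with label $(2b,0)$. The remaining shell has relative volume at most $12/m$. Divide it into children of relative side $1/m$, with label $(b,1)$.
\item If $k\ge1$, apply Lemma~\ref{lem:restore} to $\ph_{Q,b}$. The children have relative side $\Xi_k^{-C_*}$. A proportion at least $1-1/\Xi_k$ get the label $(b,0)$, and the others get $(b,k+1)$.
\end{itemize}
The scaling rule shows that these labels are correct.

For a cube of side $r$ and label $(b,k)$, put
\[
\Psi(Q)=(br^3)^{-\beta}w_k,\qquad\beta=\frac1{30C_*^2},\quad w_0=1,\quad w_k=2\,\Xi_k^{3\beta C_*}\ \ (k\ge1).
\]
The average of $\Psi$ over the children of $Q$, weighted by volume, is at most $\Psi(Q)$. For $k\ge1$ this follows from
\[
\Xi_k^{3\beta C_*}\big(1+\Xi_k^{-1}w_{k+1}\big)=\Xi_k^{3\beta C_*}\big(1+2\,\Xi_k^{-4/5}\big)\le w_k .
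\]
For $k=0$ it follows from
\begin{equation}\label{eq:drift}
\big(2(1-4/m)^3\big)^{-\beta}+24\,m^{3\beta-1}\,\Xi_1^{3\beta C_*}\le1 .
\end{equation}
Since $\Xi_1=O(m^4)$ and $15\beta C_*\le1/2$, the left side of \eqref{eq:drift} tends to $2^{-\beta}$ as $\Lambda\to\infty$. So \eqref{eq:drift} holds once $\Lambda$ exceeds an absolute constant.

Stop at a cube if $\Psi>2^{4\beta l}$, and call it a failure. Stop also at a cube with $b=2^{20l}$ which is not a failure, and call it a success; its label has $k=0$. Every cube of the tree other than a failure satisfies $r^{-3}w_k^{1/\beta}\le2^{24l}$. Hence
\begin{equation}\label{eq:sizes}
r\ge2^{-8l},\qquad\text{and}\qquad\Xi_k^{C_*}\le2^{8l}\ \text{ if }k\ge1 .
\end{equation}
Each generation reduces the side by a factor of $1-4/m$ or less, so the tree has depth $O(l)$. By the averaging property, $\sum|Q|\Psi(Q)\le1$ over the leaves. The failures therefore have volume at most $2^{-4\beta l}$. By \eqref{eq:sizes} and the scaling and gluing rules, the final function is $2^{Cl}$-admissible, and is unaltered within distance $2^{-Cl}$ of $\partial Q_0$.

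Keep those grid cubes $Q$ of side $2^{-9l}$ for which $3Q$ lies in a success and the gradient has modulus at least $2^{11l}$ in $3Q$. In a success the Hessian is $2^{20l}\I$, so the last condition excludes a bounded number of grid cubes from it. By \eqref{eq:sizes}, we lose a proportion $O(2^{-l})$ of each success.

Finally, let $S$ be the set of points at which the chosen minorant has $|p|<1$. It misses the kept cubes $3Q$ and the unaltered boundary layer. Apply Lemma~\ref{lem:lift} to $S$, with $\Theta=2^{Cl}$ and $C$ large. All minorants become regular, and nothing changes in the cubes $2Q$ or in a thinner boundary layer.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Let $l_j=l_0+j$, with $l_0$ large, and put
\[
r_0=N_0=1,\qquad r_{j+1}=2^{-9l_j}r_j,\qquad N_{j+1}=2^{2l_j}N_j .
\]
Start with $Q_0$ and $\ph_0=\frac12|x|^2+3x_1-10$. Suppose that we have $\ph_j$ and disjoint cubes $Q$ of side $r_j$, with $\nabla^2\ph_j=N_jr_j^{-2}\I$ and $|\nabla\ph_j|\ge N_j/r_j$ in each $2Q$. Let $K_j$ be the union of their closures. Apply Lemma~\ref{lem:step} with $l=l_j$ in each of them, scaled with $b=N_jr_j^{-2}$. This gives $\ph_{j+1}$ and the next family of cubes, with the same properties. Define $\ph=\ph_j$ outside $K_j$. For $l_0$ large,
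\[
|K|\ge\prod_j(1-2^{-cl_j})>1-\eta .
\]

We check Assumption~\ref{ass} with $\Theta_j=2^{C'l_j}$ and $C'$ large. Since $r_j=N_j^{-9/2}$ and $\log N_j$ grows like $j^2$, (a) holds.

The $r_j/2$-neighbourhood of $K_j$ lies in $K_{j-1}$, which gives the separation in (b). Outside $K_{j+2}$, and near $K_0$, we have
\[
|\nabla\ph|\le\sum_{i\le j+1}2^{Cl_i}N_i/r_i\le\Theta_jN_j/r_j .
\]
The alterations made in a cube of generation $i$ stay at distance $2^{-Cl_i}r_i$ from its boundary. So for $x\in S_j$ we have $\ph=\ph_{j+1}$ in $B(x,r_j/\Theta_j)$. If this ball lies in a cube of generation $j$, Lemma~\ref{lem:step} supplies the regular minorant. If not, $\ph$ coincides in the ball with $\ph_j$, which is a quadratic there and is its own regular minorant. Thus (b) holds.

The Hessian of a minorant has a positive eigenvalue, so an admissible function has no interior maximum. Hence on each cube of generation $j$ the maximum of $\ph_{j+1}$ equals that of $\ph_j$. If $x\in K_{j+1}$ and $|v|=r_{j+1}/2$, then
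\[
\ph_{j+1}(x)=\tfrac12\big(\ph_{j+1}(x+v)+\ph_{j+1}(x-v)\big)-\tfrac18N_{j+1}.
\]
By induction $\ph_j$ and $\ph_{j+1}$ are at most $-N_j/8$ on $K_j$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Reduce to \eqref{eq:normal}, and dilate so that $\bar\Omega\subset\frac12Q_0$. This changes only $\omega$ and the required smallness of $\eta$. Apply Propositions~\ref{prop:weight} and~\ref{prop:field}. The set $S_0$ has interior, so for small $\eta$ the field is non-trivial in $Q_0$, by Proposition~\ref{prop:field}(ii). By Theorem~\ref{thm:NW} it vanishes on no non-empty open subset of $Q_0$. The set $K\cap\bar\Omega$ has the required properties.
\end{proof}

\section{The case of a weakly anisotropic medium}

Any departure from $\kappa=1$, however small, is enough to destroy (S). The proportionality hypothesis of \cite{Vog,Oka} is therefore necessary as well as sufficient, among conditions on the values of the coefficients at the point.

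\begin{thm}\label{thm:point}
Let $(\eps_*,\mu_*)$ be a constant pair with $\kappa(\eps_*,\mu_*)>1$, and let $\omega>0$. In a ball centred at $0$ there exist smooth $\eps,\mu$, with $\eps-\eps_*$ and $\mu-\mu_*$ vanishing to infinite order at $0$, and a non-trivial smooth solution of \eqref{eq:maxwell} such that, for some $s>0$,
\[
|\E(x)|+|\Hh(x)|\le\exp(-|x|^{-s}).
\]
In the biaxial case one can take $\mu\equiv\mu_*$.
\end{thm}

\begin{proof}
We may assume that $\mu_*=\I$ and $\eps_*=\diag(a_1,a_2,a_3)$, with $a_1<a_3$. At $x\in S^2$ the function $\log|x|$ has gradient $x$ and Hessian $X=\I-2x\otimes x$. We have $\tr_{\I,P}X\ge0$ for every plane $P$. At $x=e_1$, the plane spanned by $e_1$ and $e_3$ gives $\tr_{\eps_*,P}X=a_3-a_1>0$. So $\F(x,X)>0$ on a closed cap $\Sigma$ around $e_1$.

Choose $f\in C^\infty(S^2)$ with $\Delta_{S^2}f=1$ outside $\Sigma$, and extend it homogeneously of degree zero. At $x\in S^2\setminus\Sigma$ we have $\nabla^2f\,x\cdot x=0$, and $\nabla^2f\,v\cdot v\ge1/2$ for some unit vector $v\perp x$. Put $\psi=\log|x|+\delta f$. On the plane spanned by $v$ and $\nabla\psi=x+O(\delta)$,
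\[
\tr_{\I,P}\nabla^2\psi\ge\delta/2-O(\delta^2).
\]
Thus for small $\delta>0$ we have $\F(\nabla\psi,\nabla^2\psi)>0$ on all of $S^2$. The function $\ph=-e^{-s\psi}$ has Hessian $se^{-s\psi}(\nabla^2\psi-s\nabla\psi\otimes\nabla\psi)$, so it has the same property for small $s>0$. It is negative and homogeneous of degree $-s$. Assumption~\ref{ass} therefore holds with $K_j=\bar B(0,2^{-j})$, $r_j=2^{-j}$, $N_j=2^{sj}$ and $\Theta_j$ a large constant. Apply Proposition~\ref{prop:field} to a large multiple of $\ph$.
\end{proof}

The usual route to (M), which passes through (S), is thus closed. Property (M) nevertheless survives when $\kappa$ is close to $1$.

\begin{thm}\label{thm:weak}
There is an absolute constant $\kappa_0>1$ with the following property. Let $\eps,\mu$ be locally Lipschitz and let $(\E,\Hh)$ be a non-trivial solution of \eqref{eq:maxwell}. Then $(\E,\Hh)\ne0$ almost everywhere in the set $\{x\in\Omega:\kappa(\eps(x),\mu(x))<\kappa_0\}$.
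\end{thm}

We count cubes with large doubling index, as in Logunov \cite{Log} and Logunov and Malinnikova \cite{LM}, but we must allow the index to grow at small scales. Write $u=(\E,\Hh)$, which belongs to $H^1_{\rm loc}$ by \cite{Web}, and put
\[
\N(x,r)=\log\big(\|u\|_{L^2(B(x,8r))}/\|u\|_{L^2(B(x,r))}\big).
\]
This is finite by Theorem~\ref{thm:NW}.

\begin{lem}\label{lem:growth}
For each $0<s\le1/2$ there are $\delta,C_s>0$ with the following property. Suppose that $\omega\le1$, and that $\eps-\I$ and $\mu-\I$ have norm at most $\delta$ in $W^{1,\infty}(B(0,20))$. Then for $x\in Q_0$, $r\le2$ and $0<t\le1$,
\begin{equation}\label{eq:growth}
\N(x,tr)\le4t^{-s}\big(\N(x,r)+C_s\big).
\end{equation}
\end{lem}

\begin{proof}
Scale to $x=0$, $r=1$, and write $\|u\|_\rho$ for the $L^2$ norm on $B(0,\rho)$. Let $T=4^{1/s}$ and $\phi(\rho)=\rho^{-\sigma}$. Choose $\sigma>0$ so small that
\[
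\phi(t/2)-\phi(8t)\le3\big(\phi(1)-\phi(4)\big)\qquad(1/T\le t\le1/8).
\]
This is possible because the ratio of the two differences tends to $2$ as $\sigma\to0$.

Let $\|\cdot\|$ denote the $L^2$ norm after multiplication by $e^{\tau\phi(|x|)}$. The Hessian of $\phi(|x|)$ has trace $\sigma^2|x|^{-\sigma-2}>0$ on every plane containing $x$. So for small $\delta$, and $A=\eps$ or $A=\mu$, H\"ormander's condition holds in $1/(4T)\le|x|\le9$. The classical Carleman estimate then reads
\[
\tau^{3/2}\|f\|\le C\|\dive(A\nabla f)\|\qquad(\tau\ge C)
\]
for smooth $f$ supported in this annulus, with $C$ depending only on $s$. See \cite[Theorem 8.3.1]{Hor}, and \cite[Section 4]{FVW} for Lipschitz coefficients.

Let $v$ be an $H^1$ vector field supported in $1/(2T)\le|x|\le8$. With summation over $i,j$,
\begin{equation}\label{eq:leis}
\dive(A\nabla v_k)=\partial_i\big(A_{ij}(\partial_jv_k-\partial_kv_j)-(\partial_kA_{ij})v_j\big)+\partial_k\dive(Av).
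\end{equation}
The right side is $\dive F_k$, with $|F|\le C(|\nabla\wedge v|+|\dive Av|+|v|)$. The energy estimate gives $\|\nabla v\|\le C(\tau\|v\|+\|F\|)$. Let $v_h$ be the mollification of $v$ at scale $h=\gamma/\tau$. Friedrichs' commutator estimate gives
\[
\|\dive(A\nabla v_h)\|\le C(h^{-1}\|F\|+\|\nabla v\|),\qquad\text{and}\qquad\|v-v_h\|\le Ch\|\nabla v\| .
\]
Apply the Carleman estimate to $v_h$. Taking $\gamma$ small and then $\tau$ large, we obtain
\[
\tau^{1/2}\|v\|\le C\big(\|\nabla\wedge v\|+\|\dive Av\|\big).
\]

Use this for $\chi\E$ and $\chi\Hh$, where $\chi=1$ for $t\le|x|\le4$ and $\chi$ is supported in $t/2\le|x|\le8$. Since $\dive\eps\E=\dive\mu\Hh=0$, and the terms containing $\omega$ can be absorbed,
\[
e^{\tau\phi(\rho)}\|u\|_\rho\le Ce^{\tau\phi(t/2)}\|u\|_t+Ce^{\tau\phi(4)}\|u\|_8\qquad(t\le\rho\le1).
\]
Take $\tau=\N(0,1)/(\phi(1)-\phi(4))+C'$, with $C'$ large. Then the last term is at most half of the left side for $\rho=1$, and hence at most the first term on the right. Taking $\rho=8t$ gives $\N(0,t)\le3\N(0,1)+C$ for $1/T\le t\le1/8$. For $1/8\le t\le1$ we have $\N(0,t)\le\N(0,1)+\N(0,1/8)$. Thus
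\[
\N(0,t)+C_s\le4\big(\N(0,1)+C_s\big)\qquad(1/T\le t\le1),
\]
and iteration gives \eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We shall choose an absolute $s$. Let $\delta$ be given by Lemma~\ref{lem:growth}, and put $\kappa_0=1+\delta/2$. Near a point where $\kappa<\kappa_0$, the reductions of the introduction and a dilation produce the hypotheses of that lemma. It suffices to prove under these hypotheses that $u\ne0$ almost everywhere in $Q_0$.

For a cube $Q\subset Q_0$ of side $\ell$, define
\[
\N^*(Q)=\sup\big\{(r/2\ell)^s\N(x,r):\ x\in Q,\ 0<r\le2\ell\big\}.
\]
By \eqref{eq:growth},
\begin{equation}\label{eq:star}
\N^*(Q)\le4\sup_{x\in Q}\N(x,2\ell)+4C_s<\infty .
\end{equation}
Divide $Q$ into $n^3$ equal cubes $q$ of side $h=\ell/n$. Each satisfies $\N^*(q)\le n^s\N^*(Q)$. We show that one of them does much better.

Let $f(x)=\log\|u\|_{L^2(B(x,h/4))}$, and let $O$ be the oscillation of $f$ on $Q$. For $x,y\in Q$ we have $B(y,h/4)\subset B(x,2\ell)$. Summing $\N(x,r)$ over the radii $r=8^kh/4\le2\ell$ gives
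\[
O\le Cn^{1/2}(\log n)\,\N^*(Q),
\]
with $C$ absolute. Let $z$ be the centre of $Q$, and let $x_0$ maximise $f(x)-5(O+1)|x-z|/\ell$ in $\bar Q$. Then $|x_0-z|\le\ell/5$. For $n\ge100$ it follows that $f\le f(x_0)+90(O+1)/n$ in $B(x_0,18h)$. If $x_0\in\bar q$ and $x\in q$, then
\[
B(x_0,h/4)\subset B(x,2h)\subset B(x,16h)\subset B(x_0,18h).
\]
Covering the last ball by a bounded number of balls of radius $h/4$, we get $\N(x,2h)\le90(O+1)/n+C$. By \eqref{eq:star} we can fix an absolute $n$ such that, for this cube $q$,
\[
\N^*(q)\le\tfrac12\N^*(Q)+C_s' .
\]

Now fix $s$ so small that $\theta:=(1-n^{-3})n^s+\frac12n^{-3}<1$. Let $a_k$ be the average of $\N^*$ over the grid of side $n^{-k}$ in $Q_0$. Then $a_{k+1}\le\theta a_k+C_s'$, so $(a_k)$ is bounded. By Fatou's lemma,
\[
\liminf_{k\to\infty}\N(x,2n^{-k})<\infty\quad\text{for almost every }x\in Q_0 .
\]

On the other hand, let $x$ be a density point of $Z=\{u=0\}$. We argue as in \cite{dFG}, using the inequalities of H\"older and Sobolev, and Caccioppoli's inequality for \eqref{eq:leis}. As $r\to0$,
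\[
\|u\|_{L^2(B(x,r))}\le Cr^{-1}|B(x,r)\setminus Z|^{1/3}\|u\|_{L^2(B(x,8r))}=o(1)\,\|u\|_{L^2(B(x,8r))}.
\]
So $\N(x,r)\to\infty$. Hence $|Z\cap Q_0|=0$.
\end{proof}

\section{The case of scattering by a medium with invisible defects}

We return to the scattering problem of \cite{BCT}. The medium is the vacuum outside a ball. An incident field is a solution of the vacuum equations in $\R^3$. The total field solves \eqref{eq:maxwell} in $\R^3$, and its difference from the incident field satisfies the Silver--M\"uller radiation condition.

\begin{thm}\label{thm:defect}
Let $\Omega$ be bounded and let $\omega,\eta>0$. There exist a smooth medium with $\mu\equiv\I$ and with $\eps=\I$ outside a ball, a non-zero incident field, and a compact set $D$ with $|\Omega\setminus D|<\eta$, such that the total field vanishes on $D$. Consequently the same field solves the scattering problem after $\eps$ and $\mu$ are replaced on $D$ by arbitrary bounded measurable coefficients.
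\end{thm}

\begin{proof}
Follow the proof of Theorem~\ref{thm:main} with $\mu_*=\I$ and $\eps_*$ biaxial, and let $D=K$. The set $S_0$ contains a fixed boundary layer of $Q_0$. By Proposition~\ref{prop:field}(ii), we can arrange that $\E\ne0$ on the boundary of a smaller concentric cube containing $K$ and $\bar\Omega$. In the original coordinates this cube is a parallelepiped $P$. Extend $\eps$ from a neighbourhood of $\bar P$ to a smooth medium which is the vacuum outside a ball. Write $\Lo=\nabla\wedge\nabla\wedge-\omega^2\eps$. The outgoing problem for $\Lo$ with compactly supported $L^2$ sources is uniquely solvable, by \cite{BCT} and \cite[Theorem 2.10]{PWW}.

We use the standard Runge argument. Let $P'$ be bounded, open and convex, let $\U$ be a solution near $\bar P'$, and let $B'$ be a distant ball. Suppose that $f\in L^2(P')^3$ annihilates all outgoing fields with sources in $B'$. By reciprocity, the outgoing solution of $\Lo v=f$ vanishes in $B'$, and so outside $\bar P'$ by Theorem~\ref{thm:NW}. Thus $\int f\cdot\U=\int v\cdot\Lo\U=0$. Hence $\U$ is a limit in $L^2(P')$ of solutions in any given larger ball. Iterate this along an exhaustion of $\R^3$ with summable errors, take real parts, and use interior regularity. We obtain solutions $\tilde\E$ of $\Lo\tilde\E=0$ in $\R^3$ which approximate $\E$ in $C^2$ near $\bar P$.

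Join $\E$ to $\tilde\E$ by a cut-off in a thin shell outside $P$ on which $\E\ne0$, and absorb the small error in $\eps$ by \eqref{eq:absorb}. This gives a non-trivial solution in $\R^3$ which vanishes on $D$. Subtract from it the outgoing vacuum field generated by the source $\omega^2(\eps-\I)\E$. What remains is the incident field, and it is non-zero by the uniqueness theorem of \cite{BCT}.
\end{proof}

\begin{rem}
The constants $\kappa_0$ and $\kappa_1$ given by our proofs are far apart, and we have not determined whether (M) holds between them. Nor do we claim that the exponent $s$ in Theorem~\ref{thm:point} is optimal. When $\mu_*^{-1}\eps_*$ has a double eigenvalue, our examples perturb both coefficients, and we do not know whether $\mu$ can then be kept constant.
\end{rem}

\end{document}
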